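# Counting and sampling the 1-factorizations of the complete graph via the switch Markov chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** The switch Markov chain samples graphs with prescribed degrees. Much less is known when the edges have colours and the degrees are prescribed in each colour. We treat the extreme case, the 1-factorizations of $K_n$. We show that the number of ordered 1-factorizations is
$$\left(\tfrac12+o(1)\right)(n/e^2)^{n^2/2}(4\pi)^{n/2}e^{3n/4-5/6},$$
and that an asymptotically uniform one can be generated in polynomial time. The proof uses the switch chain as an analytic tool, to compare the union of some colour classes with a random regular graph. Another application is a monotone coupling of random regular graphs of even order.

## 1. Introduction

Random realizations of a degree sequence are a standard null model for networks. Kannan, Tetali and Vempala [KTV] proposed to generate them by the **switch Markov chain**. Its rapid mixing was proved for all $P$-stable classes in [EGMMSS] (Erdős, Greenhill, Mezei, Miklós, Soltész and Soukup, 2022). It has since been proved for all bipartite degree sequences [FQW] (Fu, Qin and Wang, 2026), and a proof for all unconstrained sequences has been announced in [OAI] (OpenAI, 2026).

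These results concern one type of edge. Suppose instead that the edges of $K_n$ are to be coloured, with a prescribed degree sequence in each colour. The most constrained regular instance has $n-1$ colours, each of degree one. Its realizations are the **1-factorizations** of $K_n$, which exist for even $n$. We treat the colours as labelled, and write $F_n$ for the number of realizations. Table 1 summarizes earlier work.

| Object | Counting | Sampling |
|---|---|---|
| one regular graph | asymptotic formula [LW] | switch chain |
| $k$ disjoint perfect matchings | formula for $k=o(n^{5/6})$ [McL] | |
| 1-factorization | $((1+o(1))n/e^2)^{n^2/2}$ [LL, FJS] | heuristics, such as [DS] |

*Table 1. Earlier results for regular factors of $K_n$.*

Throughout, $n\to\infty$ through even integers, and distances between distributions are in total variation.

**Theorem 1.1** (proved in Section 7).
$$F_n=\left(\tfrac12+o(1)\right)\left(\frac n{e^2}\right)^{n^2/2}(4\pi)^{n/2}\,e^{3n/4-5/6}.$$

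For $n=10,12,14$, the exact values (see [KÖ]) are $0.971$, $0.999$ and $0.996$ times the main term.

**Theorem 1.2** (proved in Section 8). *There is a randomized polynomial-time algorithm whose output is at distance $o(1)$ from a uniformly random 1-factorization of $K_n$.*

**Theorem 1.3** (proved in Sections 7 and 8). *Consider a uniformly random 1-factorization of $K_n$.*

*(a) Its first $k\le n^{1/200}$ colour classes are at distance $o(1)$ from a uniformly random sequence of $k$ disjoint perfect matchings.*

*(b) If $d\to\infty$ and $n-d\to\infty$, the union of its first $d$ colour classes is at distance $o(1)$ from a uniformly random $d$-regular graph.*

**Comparison with previous results.** The problem of estimating $F_n$ goes back at least to [Cam] (Cameron, 1976). The bounds of [LL] (Linial and Luria, 2013) and [FJS] (Ferber, Jain and Sudakov, 2020) determine the leading two terms of $\log F_n$. Factorizations into $o(n)$ regular factors are the subject of a conjecture in [HM] (Hasheminezhad and McKay, 2023). We know of no earlier polynomial-time sampler with a proved guarantee.

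The idea of the proof is to delete random perfect matchings one at a time. This is nearly unbiased if the product of the numbers of available choices is concentrated. Concentration is needed under the uniform distribution on 1-factorizations, about which little is known in advance. We therefore run the switch chain *from that distribution*. A long switching argument shows that the number of perfect matchings hardly changes along the way. The total change is bounded by a small multiple of the logarithm of the initial density. That logarithm is in turn bounded by the total change, so both are small.

### 1.1 Some related approaches

Expansions for matchings of dense graphs were used for Latin rectangles in [GM] (Godsil and McKay, 1990) and recently in [Li] (Li, 2026). Transferring very unlikely events by permanent bounds comes from [MW] (McKay and Wanless, 1999). Comparing consecutive degrees through the concentration of the number of perfect matchings is due to [Gao] (Gao, 2023), and was developed in [HLMP] (Hollom, Lichev, Mond and Portier, 2025).

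Lemma 3.2 uses the exchangeable pair method of [Cha]. Lemma 4.1 uses the Bochner method of [BCDP]; a bipartite version for degrees up to a small power of $n$ is in [TY].

### 1.2 Structure of the paper

Section 2 collects notation and known results. Section 3 treats dense graphs. Sections 4 and 5 treat sparse graphs by the switch chain, and Section 6 treats a small number of colours. Section 7 proves the counting theorem, and Section 8 gives the applications.

## 2. Definitions and preliminaries

Put $m=n-1$. The letters $C,c$ denote positive absolute constants that may change, and $n$ is always large. "Whp" means with probability $1-o(1)$. Fix
$$\delta=\tfrac1{100},\quad \alpha=10^{-6},\quad D=\lceil n^\alpha\rceil,\quad \gamma_d=d^{-1-\delta/5},\quad K_*=n\log^{5/2}n .$$

Let $N_d$ be the number of $d$-regular graphs on $[n]$, and $U_d$ the uniform distribution on them. We identify a graph with its adjacency matrix and write $\bar G$ for its complement. For a $d$-regular $G$, put $p=d/m$, $q=1-p$ and $X=G-p(J-I)$.

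Let $\operatorname{pm}(G)$ be the number of perfect matchings of $G$. Let $F(G)$ be the number of its **factorizations**, that is, ordered partitions $(M_1,\dots,M_d)$ into perfect matchings. For a factorization, write $G_j=M_1\cup\dots\cup M_j$. Define
$$P_d=\mathbb E_{U_d}\operatorname{pm},\quad \Pi_d=P_1\cdots P_d,\quad w(G)=\frac{\operatorname{pm}(G)}{P_d},\quad \varphi(G)=\frac{F(G)}{\Pi_d},\quad \tau_d=\mathbb E_{U_d}|w-1|.$$
Counting pairs $H\subset G$ of regular graphs of degrees $d-1$ and $d$ gives the first identity below, and the others follow:
$$N_dP_d=N_{d-1}P_{n-d},\qquad N_d\Pi_d=P_{n-d}\cdots P_m,\qquad N_d\Pi_d\Pi_{m-d}=\Pi_m. \tag{2.1}$$

Let $\mu$ be the uniform distribution on the factorizations of $K_n$. Let $\rho_j$ be the uniform distribution on the $R_j$ sequences of $j$ disjoint perfect matchings.

We use standard concentration inequalities and the following results.

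* **(A)** (Kahn and Lovász; see [AF].) A $d$-regular graph has $\operatorname{pm}(G)\le (d!)^{n/2d}$.
* **(B)** [LW] Uniformly for $1\le d\le n-2$, we have $N_d\sim\sqrt2\,e^{1/4}(p^pq^q)^{nm/2}\binom md^n$.
* **(C)** [McK] Let $g_i\le t\le n^{1/10}$ have even sum $\Sigma\ge n/2$, and let $H$ have maximum degree at most $t$. The number of graphs with degrees $(g_i)$ that avoid the edges of $H$ is
$$\frac{(\Sigma-1)!!}{\prod g_i!}\exp\Big(-\lambda-\lambda^2-\sum_{ij\in H}\frac{g_ig_j}{\Sigma}+O(t^4/n)\Big),\qquad \lambda=\sum_i\frac{g_i(g_i-1)}{2\Sigma}.$$
* **(D)** [Gao] For $3\le d\le n^{1/100}$, we have $\operatorname{Var}_{U_d}w=O(d^{-3})$.
* **(E)** [Jan, MRRW] For fixed $d\ge3$, the law of $G_d$ under $\rho_d$ and the law $U_d$ are mutually contiguous.
* **(F)** [CLL] A $d\times d$ matrix whose rows have Euclidean norm 1 has permanent at most $d!/d^{d/2}$ in modulus.

By (B), every set $\mathcal A$ of graphs satisfies
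$$U_d(\mathcal A)\le n^n\Pr(G(n,p)\in\mathcal A).\tag{2.2}$$
By (C), if $H$ is $j$-regular with $j\le n^{1/100}$, then $\operatorname{pm}(\bar H)=(n-1)!!\,e^{-j/2+O(j^4/n)}$. Hence, in this range,
$$w(\bar H)=1+O(j^4/n),\qquad R_j\sim((n-1)!!)^je^{-j(j-1)/4}\sim N_j\Pi_j.\tag{2.3}$$
In particular, $\mathbb E_{U_j}\varphi\sim1$, and $G_j$ has law $(1+o(1))\varphi\, U_j$ under $\rho_j$. Also, the first $i$ matchings under $\rho_j$ have law $(1+o(1))\rho_i$.

**Lemma 2.1.** *Let $G$ be $d$-regular and $0\le a\le d$. At most $x\Pi_d$ factorizations of $G$ satisfy $\varphi(G_a)\prod_{a<j\le d}w(G_j)\le x$.*

*Proof.* Delete uniformly random perfect matchings down to degree $a$, then factorize the rest uniformly. Each factorization in question arises with probability at least $1/(x\Pi_d)$. ∎

**Lemma 2.2.** *Suppose that $H$ has maximum degree at most $n/10$. A uniform perfect matching of $\bar H$ contains any given $i\le n/10$ edges with probability at most $(2/n)^i$.*

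*Proof.* Condition on containing a set $R$ of fewer than $n/10$ edges. An additional edge $uv$ can be switched out against at least $n/2$ oriented matching edges outside $R$. The original matching is recoverable from the result. ∎

## 3. Dense degree sequences

In this section $n^{1-\delta}\le d\le m-1$. Put $r=q/p$, $\nu=\sqrt n\log^2n$ and $Y=\operatorname{tr}X^3$. Call $G$ **typical** if
$$\|X\|\le\nu,\qquad |\operatorname{tr}X^4-2n^3p^2q^2|\le n^{11/4}\log^3n .$$
In $G(n,p)$ we have $\mathbb E\|X\|=O(\sqrt n)$ and $\mathbb E\operatorname{tr}X^4=2n^3p^2q^2+O(n^2)$. The operator norm and the Schatten 4-norm are convex, $\sqrt2$-Lipschitz functions of the edge indicators. Talagrand's inequality and (2.2) therefore give
$$U_d(\text{not typical})\le \exp(-cn\log^4n).\tag{3.1}$$

**Lemma 3.1.** *For typical $G$, we have $|Y|/d^3=o(1)$ and*
$$\operatorname{pm}(G)=(n-1)!!\;p^{n/2}\exp\Big(\frac r4+\frac{r(r+5)}{12n}+O\big(n^{-6/5}+|Y|/d^3\big)\Big).$$

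*Proof.* Put $B=X/d$, $\lambda=\nu/d\le n^{-1/2+2\delta}$ and $s=\operatorname{tr}B^2=rn/m=O(n^\delta)$. The diagonal of $B$ is zero, and its entries have modulus at most $1/d$. Each row has sum $0$ and squared norm $s/n\le1/d$. Also $|\operatorname{tr}B^3|\le\lambda s=o(1)$.

Let $\kappa_k$ be the sum, over the $k$-edge matchings of $K_n$, of the products of the corresponding entries of $B$. Expanding $G/d=(J-I)/m+B$ gives
$$\operatorname{pm}(G)=(n-1)!!\,p^{n/2}\sum_kc_k\kappa_k,\qquad c_k=\prod_{i<k}(1-2i/m)^{-1}\le e^k .$$

*Large $k$.* Let $\xi$ be a standard real Gaussian vector, and $g=B^{1/2}\xi$ with a complex symmetric square root. Then $\sum g_i=0$ and $\sum g_i^2=\xi^TB\xi$. Wick's formula gives $\sum\kappa_kt^{2k}=\mathbb E\prod(1+tg_i)$.

For complex $z$ we have $\log|1+z|\le\Re(z-z^2/2)+C\min(|z|^2,|z|^3)$. Thus, for $|t|=4$,
$$\Big|\prod(1+tg_i)\Big|\le\exp\big(-\Re(t^2)\,\xi^TB\xi/2+C\zeta^2\big),\qquad \zeta^2=\sum\min(|g_i|^2,|g_i|^3).$$
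The function $\zeta$ is $O(\sqrt\lambda)$-Lipschitz in $\xi$, and $\mathbb E\zeta^2=O(n\lambda^{3/2})=O(n^{0.28})$. By Cauchy–Schwarz and Gaussian concentration, the right side has expectation at most $\exp(Cn^{0.28})$. So $|\kappa_k|\le16^{-k}\exp(Cn^{0.28})$, and the terms with $k>k_0=n^{0.3}$ contribute $O(n^{-2})$.

*Small $k$.* The indicator that $2k$ indices are distinct equals $\sum_{\sigma\in S_{2k}}\operatorname{sgn}(\sigma)\mathbf 1[\text{the indices are constant on the cycles of }\sigma]$. Each $\sigma$ defines a multigraph with $k$ edges whose vertices are the cycles of $\sigma$. Its *value* is the sum, over all maps of its vertices to $[n]$, of the product of the entries of $B$ on its edges.

The exponential formula gives $\sum\kappa_kt^k=\exp(\sum a_kt^k)$ as formal series. Here $2^kk!\,a_k$ is the signed sum of the values of the connected multigraphs. Loops and vertices of degree one give value zero.

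Consider the remaining multigraphs with $k-x$ vertices. At most $(2k)!\,(2k)^{2x}/(k-x)!$ permutations produce them, so their total coefficient is at most $2^k(2k)^{3x}$ in modulus.

If $x=0$, the multigraph is a cycle. It contributes $(-1)^k\operatorname{tr}B^k/(2k)$, and $|\operatorname{tr}B^k|\le\lambda^{k-2}s$.

If $x\ge1$, there are $v\le2x$ branch vertices, joined by $v+x$ paths. A path of length $\ell$ contributes an entry of $B^\ell$, of modulus at most $\lambda^{(\ell-2)^+}/d$. So the value is at most
$$n^{-(1-3\delta)x}\lambda^{\sum(\ell-2)^+},\qquad\text{where }\textstyle\sum(\ell-2)^+\ge(k-6x)^+ .$$
Use $(2k)^{3x}\le(12x)^{3x}e^{(k-6x)^+/2}$. Even with an extra weight $2^k$, the terms with $x\ge2$ and $k\le k_0$ total at most $\sum_{2\le x\le k_0}(Cx^3n^{-0.97})^x=O(n^{-3/2})$. The terms with $x=1$ and a path of length at least 3 total $O(n^{-4/3})$.

Four kinds of multigraph with $x=1$ remain.

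* Two double edges joined by a path have value $0$, since $B^2$ has constant diagonal and $B\mathbf 1=0$.
* A theta graph with a path of length 2 has value at most $\lambda s/d$ in modulus, by Cauchy–Schwarz.
* The triple edge contributes $\frac13\sum B_{ij}^3=r(r-1)/(3n)+O(n^{-3/2})$ to $a_3$.
* Two double edges sharing a vertex contribute $-3s^2/(4n)$ to $a_4$.

Typicality gives $\operatorname{tr}B^4=2r^2/n+O(n^{-6/5})$. Put $\eta=n^{-6/5}+|\operatorname{tr}B^3|$. We conclude that
$$f(t):=\exp\Big(\sum_{k\le k_0}a_kt^k\Big)=e^{st^2/4}\Big(1+\frac{r(r-1)}{3n}t^3-\frac{r^2}{2n}t^4+\sum_k b_kt^k\Big),\qquad\sum_k2^k|b_k|=O(\eta).$$
The coefficients of $f$ beyond $k_0$ are negligible. For $k\le k_0$ we have $c_k=1+k(k-1)/m+O(k^4/n^2)$. Therefore
$$\sum c_k\kappa_k=f(1)+\frac{f''(1)}m+O(e^{s/4}\eta)=e^{s/4}\Big(1+\frac{r^2+2r}{12n}+O(\eta)\Big).$$
Finally, $s/4=r/4+r/(4n)+O(n^{-3/2})$. ∎

**Lemma 3.2.** *For integers $1\le k\le2K_*$, we have $(\mathbb E_{U_d}Y^{2k})^{1/2k}\le C\nu^3\sqrt k$.*

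*Proof.* Put $\bar d=m-d$ and $W=X^2$. Consider the tuples $(a,b,c,e)$ with $ab,ce\in G$ and $bc,ea\in\bar G$. Switching such a tuple changes $Y$ by
$$\nabla Y=6(W_{bc}+W_{ea}-W_{ab}-W_{ce})-12(X_{ac}+X_{be}).$$
Write $\circ$ for the entrywise product. Summing over tuples gives
$$\sum\nabla Y=12\big\langle W,\ \bar G\circ(G\bar GG)-G\circ(\bar GG\bar G)\big\rangle-24\big\langle X,(G\bar G)\circ(G\bar G)\big\rangle .$$

Let $G$ be typical, and note that $\|X\|_F^2=nd\bar d/m$. On $\mathbf 1^\perp$ we have $G=X-pI$ and $\bar G=-X-qI$. So $G\bar GG$ and $\bar GG\bar G$ equal $d^2\bar dJ/n$ and $d\bar d^2J/n$, up to matrices of Frobenius norm $O(\nu^2\|X\|_F)$. Likewise $G\bar G=d\bar dJ/n$, up to Frobenius norm $O(\nu\|X\|_F)$.

We also have $d\bar G-\bar dG=-mX$, $\langle X,J\rangle=0$ and $\|W\|_F\le\nu\|X\|_F$. Hence
$$\sum\nabla Y=-12\tfrac mn\,d\bar d\,\big(Y+O(\nu^3)\big).$$
The entries of $G\bar GG$ and $\bar GG\bar G$ are at most $d\bar d$. So $\sum(\nabla Y)^2\le Cd\bar d(\|W\|_F^2+n^2)\le Cd\bar d\,\nu^6$.

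Switches are reversible, which gives
$$-\mathbb E\Big[Y^{2k-1}\sum\nabla Y\Big]=\tfrac12\mathbb E\sum\nabla Y\,\nabla(Y^{2k-1})\le2k\,\mathbb E\Big[Y^{2k-2}\sum(\nabla Y)^2\Big].$$
By (3.1), atypical graphs contribute at most $n^{6k+10}e^{-cn\log^4n}\le1$. Thus
$$\mathbb EY^{2k}\le C\nu^3\,\mathbb E|Y|^{2k-1}+Ck\nu^6\,\mathbb EY^{2k-2}+1,$$
and Hölder's inequality finishes the proof. ∎

The two lemmas, (3.1) and (A) show that, for $d\ge n^{1-\delta}$,
$$P_d=(n-1)!!\,p^{n/2}\exp\Big(\frac r4+\frac{r(r+5)}{12n}+O(n^{-6/5})\Big),\qquad\tau_d=O(n^{-6/5}).\tag{3.2}$$
For $2\le d\le n/2$, (B) and the concavity of the entropy function give $N_{d-1}/N_d\ge c\,(d/(n-d))^{n/2}$. With (2.1) and (3.2), this yields $P_d\ge c(d/e)^{n/2}$ for every $d$. By (A), every $d$-regular graph therefore satisfies
$$\log^+w(G)\le C\,n\log n/d.\tag{3.3}$$

## 4. The switch Markov chain on sparse regular graphs

In this section $D-1\le d\le n^{1-\delta}$. A **switch** replaces two disjoint edges $ab,ce$ by two non-edges $bc,ea$. Each edge is removed by between $nd-O(d^2)$ and $nd$ switches. Each non-edge is created by at most $d^2$ switches.

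We perform every available switch $s$ at rate $1/(nd)$. This chain is symmetric, and it is classical that it is irreducible. Write $\nabla_sf$ for the change in $f$, and put
$$\mathcal Lf=\frac1{nd}\sum_s\nabla_sf,\qquad\mathcal E(f,h)=\frac1{2nd}\,\mathbb E_{U_d}\sum_s\nabla_sf\,\nabla_sh .$$

**Lemma 4.1.** *The spectral gap of $\mathcal L$ is at least $1/2$.*

*Proof.* Let $\mathcal D=\mathbb E\sum_s(\nabla_sf)^2$. It suffices to show that $\mathbb E\sum_{s,t}\nabla_sf\,\nabla_tf\ge nd\,\mathcal D/4$. The terms with $s=t$ are nonnegative. We split the others into three classes.

*Commuting pairs.* Suppose that $s,t$ remove four distinct edges and create four distinct edges. They generate a square of four graphs. The products at its corners sum to the square of the alternating sum of $f$, which is nonnegative.

*Clean triples.* Suppose that $s$ exchanges $b_1,b_2$ and $t$ exchanges $b_1,b_3$ in edges $a_1b_1,a_2b_2,a_3b_3$. Suppose also that the six vertices are distinct and that no other pair $a_ib_j$ is an edge. The six ways to match the $a_i$ to the $b_j$ form a copy of $K_{3,3}$ under switches. Its Laplacian has eigenvalues $0,3,6$. So on this copy, the terms with $s\ne t$ sum to at least half the terms with $s=t$. Each switch lies in $nd-O(d^2)$ such copies. This class therefore contributes at least $(nd/2-O(d^2))\mathcal D$.

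*Other pairs.* Each $s$ has $O(d^2)$ other partners, so these contribute at least $-O(d^2)\mathcal D$. ∎

Fix $t_0=20/\alpha$, $L=3t_0$ and $\ell_0=4L+4$. Let $c_\ell(G)$ count the cycles of length $\ell$, and put $\Psi(G)=\sum_{3\le\ell\le\ell_0}c_\ell(G)d^{-\ell}$.

**Definition.** A measure $\pi$ on $d$-regular graphs, of mass at most 1, is **admissible** if:

1. $\pi\le e^{K_*}U_d$;
2. on its support, $\|X\|\le d^{3/4}$ and all codegrees are at most $d^{1-\delta}\log n$;
3. $\int\Psi\,d\pi\le\log^3n$.

Let $\pi_t$ be its evolution under the chain.

**Lemma 4.2.** *If $\pi$ is admissible, then $\int\Psi\,d\pi_t\le C\log^3n$ for all $t$. Outside a set of $\pi_t$-measure $n^{-20}$, we have $\|X\|\le d^{3/4}\log^5n$ and all codegrees are at most $d^{1-\delta}\log^2n$. The same conclusions hold for $U_d$.*

*Proof. Cycles.* Each cycle is destroyed at rate at least $1/2$. Cycles with exactly one new edge are created at rate at most $nd^{\ell-1}\cdot d^2/(nd)=d^\ell$.

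A cycle with two new edges is assembled from two old paths. Either the removed edges joined these paths, or they closed them into two shorter cycles. The first case gives $O(nd^{\ell-1})$ possibilities. The second gives $O(\sum_jc_j\,nd^{\ell-j-1})$. Hence
$$\mathcal Lc_\ell\le-c_\ell/2+Cd^\ell+C\sum_{3\le j<\ell}c_jd^{\ell-j}.\tag{4.1}$$
Induction on $\ell$ proves the first assertion.

*A birth and death bound.* Suppose that an integer statistic $Z\ge0$ changes by at most 2 in a switch. Suppose that it increases at rate at most $\beta$ and decreases at rate at least $Z/2$. Then $\mathcal Le^Z\le e^Z(7\beta-Z/4)\le-e^Z+e^{C(\beta+1)}$, so
$$\mathbb Ee^{Z_t}\le e^{Z_0-t}+e^{C(\beta+1)}.\tag{4.2}$$
The codegree of $x,y$ is such a statistic, with $\beta=2d^2/n\le2d^{1-\delta}$. To decrease it, switch an edge from $x$ to a common neighbour against an edge that misses $N(x)\cup N(y)\cup\{x,y\}$. This proves the codegree bound.

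*The norm.* Let $1\le|S|\le|T|$ and $u=\sqrt{|S||T|}$. We show that, with the required probability, all such pairs satisfy
$$|\mathbf 1_S^TX\mathbf 1_T|\le d^{3/4}u\log^3n.\tag{4.3}$$

If $u\ge nd^{-3/4}$, Bernstein's inequality bounds the failure probability in $G(n,p)$ by $e^{-cn\log^3n}$. This suffices by (2.2), since $\pi_t\le e^{K_*}U_d$.

If $u<nd^{-3/4}$, then $p|S||T|\le2d^{1/4}u$. So we only need an upper bound on the number $Z$ of edges between $S$ and $T$. If $|T|\ge|S|\sqrt d$, then $Z\le d|S|\le d^{3/4}u$.

Otherwise $|T|\le n/\sqrt d$. Switching against edges that miss $S\cup T$ shows that (4.2) applies with $\beta=p|S||T|$. Since $Z_0\le3d^{3/4}u$,
$$\Pr(Z_t>5d^{3/4}u)\le2e^{-2d^{3/4}u}\le2e^{-2|T|\sqrt d}.$$
A union bound gives (4.3).

Every unit vector is a combination of vectors $\mathbf 1_S/\sqrt{|S|}$ with coefficients of total modulus $O(\sqrt{\log n})$, by decomposing it into level sets. So (4.3) bounds the norm as claimed.

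For $U_d$, let $t\to\infty$ in (4.1) and (4.2), starting from any graph. ∎

## 5. The effect of a switch on the number of perfect matchings

Until Theorem 5.3, assume $D\le d\le n^{1-\delta}$. Call $G$ **very good** if $\|X\|\le d^{4/5}$ and all codegrees are at most $d^{1-\delta/2}$. Call it **good** if these bounds hold with an extra factor 2. A switch takes a very good graph to a good graph.

Let $p_e$ be the probability that a uniform perfect matching contains the edge $e$. A **tadpole** is a cycle with a path attached, possibly of length zero. Put $\Theta(e)=\sum_Td^{1-|T|}$, summed over the tadpoles $T\subseteq G$ that contain $e$ and have $|T|\le\ell_0$ edges.

**Lemma 5.1.** *If $G$ is good and has a perfect matching, then $|dp_e-1|\le C(\Theta(e)+n^{-2})$.*

*Proof.* View a perfect matching $M$ as an involution. Let $Q_M$ be the random walk that moves from $x$ to a uniform neighbour of $M(x)$ other than $x$. Its matrix $(MG-I)/(d-1)$ is doubly stochastic and has norm at most $3d^{-1/5}$ on $\mathbf 1^\perp$. Hence
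$$|Q_M^t(x,y)-1/n|\le n^{-3}\qquad(t\ge t_0).\tag{5.1}$$

Fix a vertex $i$, distinct neighbours $j,j'$ of $i$, and a matching $R$ of at most $\ell_0$ edges missing these three vertices. For $M\supseteq R\cup\{ij\}$, consider the walks $i=x_0,x_1,\dots,x_L=M(j')$, each with weight $(d-1)^{-L}$. Their total weight is $(1+O(n^{-2}))/n$.

Call a walk *clean* if the edges $x_tM(x_t)$ are distinct and lie outside $R$. Clean walks correspond to alternating cycles of length $2L+2$ through $ij$ and $ij'$ that avoid $R$. Exchanging the edges along such a cycle interchanges the roles of $j$ and $j'$. Thus

($*$) *the number of pairs $(M,\text{clean walk})$ is symmetric in $j,j'$.*

An unclean walk has one or two positions that witness this. They split its $L$ steps into at most three runs, one of which has at least $t_0$ steps. Sum over the interior of $t_0$ consecutive steps of that run. By (5.1), this gives a factor at most $2/n$. What remains is a walk by $Q_M$ from $i$ and a walk by $Q_M^T$ from $M(j')$, and these still contain the witnesses.

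Consequently, the unclean walks have total weight at most $C\theta/n$. Here $\theta$ is the probability that these two random walks, each run for $L$ steps, meet $R$ or visit some matching edge twice between them.

Each step has $d-1$ choices, so $\theta=O(1/d)$ for every $M$. By ($*$), conditionally on $R\subseteq M$, all available partners of $i$ are equally likely up to a factor $1+O(1/d)$. By induction,
$$\Pr(R\subseteq M)\le(2/d)^{|R|}\qquad(|R|\le\ell_0).\tag{5.2}$$

Now take $R=\emptyset$. Let $b(j,j')$ be $n$ times the expectation of the unclean weight, counted as zero when $ij\notin M$. By ($*$),
$$p_{ij}-p_{ij'}=b(j,j')-b(j',j)+O(n^{-2}/d).\tag{5.3}$$

Expose the forward walk and then the backward walk, stopping at the first repeated matching edge. The edges seen, together with $ij'$, form an alternating path with one extra edge from an end to another of its vertices. This is a tadpole $T$ containing $ij$ and $ij'$.

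If $T$ has $a$ matching edges, then $|T|=2a$, and $a-1$ random steps were taken. By (5.2), this outcome has probability at most $(2/d)^a(d-1)^{1-a}\le Cd^{1-|T|}$. Each tadpole arises in boundedly many ways. So
$$\sum_{j'}\big(b(j,j')+b(j',j)\big)\le C\,\Theta(ij).$$
Sum (5.3) over $j'$ to finish. ∎

Put $\Gamma(G)=\sum_{e\in G}(p_e-1/d)^2$ if $G$ is good and has a perfect matching. Otherwise put $\Gamma(G)=0$.

**Lemma 5.2.** *We have $\Gamma\le Cd^{-2-\delta/2}(\Psi+1)$. Suppose that a switch joins good graphs $G,G'$. Then either neither has a perfect matching, or both do and*
$$|\log w(G')-\log w(G)|\le C\sum_e|p_e-1/d|\le Cd^{-2}.$$
*The sum is over the four switched edges, each taken in the graph containing it.*

*Proof.* By the codegree bound, an edge lies on at most $2d^{\ell-2-\delta/2}$ cycles of length $\ell$. Hence it lies in $O(d^{a-2-\delta/2})$ tadpoles with $a$ edges, and $\Theta(e)\le Cd^{-1-\delta/2}$. Counting tadpoles by their cycles gives $\sum_e\Theta(e)\le Cd\Psi$. Multiplying these two bounds and using Lemma 5.1 gives the bound on $\Gamma$.

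Let the switch replace $e_1,e_2$ by $e_3,e_4$. Let $Z_0$ and $Z_2$ count the perfect matchings of $G$ that use neither and both of $e_1,e_2$, respectively. The corresponding numbers for $G'$ are the same. Therefore
$$\operatorname{pm}(G)(1-p_{e_1}-p_{e_2})=Z_0-Z_2=\operatorname{pm}(G')(1-p_{e_3}-p_{e_4}).$$
If $\operatorname{pm}(G)>0$, then $Z_0>0$ by (5.2), so $\operatorname{pm}(G')>0$. Now take logarithms. ∎

Call a switch *good* if both its graphs are good and have perfect matchings. For $h\ge0$, let $h'$ denote its value after the switch. Each edge lies in at most $nd$ switches. So, charging each of the four edges to its own graph,
$$\frac1{nd}\,\mathbb E_{U_d}\sum_{s\text{ good}}\min(h,h')(\nabla_s\log w)^2\le C\,\mathbb E_{U_d}[h\Gamma].\tag{5.4}$$
For any other switch, either $w=w'=0$ or neither graph is very good.

**Theorem 5.3.** *(a) For $3\le d\le m$, we have $\tau_d\le C\gamma_d$.*

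*(b) Let $D\le d<m$ and $\log n\le K\le K_*$. Let $\pi\le e^KU_d$ have mass at most 1, and be admissible if $d\le n^{1-\delta}$. Then*
$$\int\log^+w\,d\pi\le C\gamma_dK.$$

*Proof.* (a) By (D) and (3.2), we may assume $D\le d\le n^{1-\delta}$.

By (2.1), $wU_d$ is the law of $H\cup M$, where $H$ has law $w(\bar H)U_{d-1}$ and $M$ is a uniform perfect matching of $\bar H$. If $\bar H$ is typical, then $w(\bar H)\le2$. The other $H$ have total mass at most $e^{-n}$. So Lemma 4.2 shows that $H\cup M$ is very good except with probability $O(n^{-20})$.

There are $O(n^id^{\ell-i})$ candidates for an $\ell$-cycle with $i\ge1$ edges in $M$. By Lemmas 2.2 and 4.2, $\mathbb E_{U_d}[w\Psi]\le C\log^3n$. Hence $\mathbb E_{U_d}[w\Gamma]\le\gamma_d^2$.

On good switches, $(\nabla\sqrt w)^2\le C\min(w,w')(\nabla\log w)^2$. On the others, $(\nabla\sqrt w)^2\le w+w'$. So (5.4) gives $\mathcal E(\sqrt w,\sqrt w)\le C\gamma_d^2$. Lemma 4.1 gives $\operatorname{Var}\sqrt w\le C\gamma_d^2$. Since $\mathbb Ew=1$,
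$$\tau_d\le2\|\sqrt w-1\|_2\le2\sqrt{2\operatorname{Var}\sqrt w}\le C\gamma_d .$$

(b) First let $d>n^{1-\delta}$. Hölder's inequality and Lemma 3.2 with $k=\lceil K\rceil$ give $\int|Y|\,d\pi\le C\nu^3\sqrt K$. The claim follows from Lemma 3.1 and (3.1)–(3.3).

Now let $d\le n^{1-\delta}$. Put $f=\log^+w$, so that $0\le f\le n$. Let $h_t$ be the density of $\pi_t$, and $I_t=\mathcal E(\sqrt{h_t},\sqrt{h_t})$. Since $\frac{d}{dt}\mathbb E[h_t\log h_t]=-\mathcal E(h_t,\log h_t)\le-4I_t$, we have
$$\int_0^\infty I_t\,dt\le K .$$
We also have
$$|\nabla h|\le(\nabla\sqrt h)^2+2|\nabla\sqrt h|\sqrt{\min(h,h')}.$$
Apply Lemma 5.2 to the first term. Apply Cauchy–Schwarz and (5.4) to the second, noting that $\int\Gamma\,d\pi_t\le\gamma_d^2$ by Lemma 4.2. The switches that are not good contribute at most $n^{-10}$. Thus
$$\Big|\frac d{dt}\int f\,d\pi_t\Big|=|\mathcal E(f,h_t)|\le C\gamma_d\big(I_t+\sqrt{I_t}\big)+n^{-10}\le C\gamma_d(I_t+1).$$
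Integrate up to $T=K+10\log n$. By Lemma 4.1,
$$\int f\,d\pi_T\le\mathbb E_{U_d}f+e^{(K-T)/2}n\le\tau_d+n^{-4}.$$
Part (a) completes the proof. ∎

## 6. Factorizations with few colours

**Lemma 6.1.** *Let $gk\le n^{1/100}$, and split a sample from $\rho_{gk}$ into $g$ consecutive groups of $k$ matchings. The joint law of their isomorphism classes is at most $1+o(1)$ times the law of the classes of $g$ independent samples from $\rho_k$.*

*Proof.* Let $G$ be $j$-regular and $H$ be $k$-regular, with $j\le n^{1/100}$. We claim that a uniform permutation $\sigma$ of the vertices satisfies
$$\Pr(\sigma H\cap G=\emptyset)\le\exp(-jk/2+n^{-1/20}).\tag{6.1}$$

Reveal $\sigma(1),\sigma(2),\dots$ in order. For $v\le n-n^{0.9}$, let $z_v$ be the proportion of unused vertices that are $G$-adjacent to the image of an earlier $H$-neighbour of $v$. Put $Z=\sum z_v$. Since $(1-z)e^z\le1$, we have $\mathbb E[e^Z;\ \sigma H\cap G=\emptyset]\le1$.

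Bonferroni's inequality gives $\mathbb EZ\ge jk/2-O(jkn^{-0.1})$. A transposition changes at most $2k$ of the numerators of the $z_v$ by at most $jk$ each, and at most $2jk$ others by 1 each. So it changes $Z$ by at most $4n^{-0.87}$. The bounded differences inequality for permutations gives $\Pr(Z<\mathbb EZ-n^{-0.1})\le e^{-\sqrt n}$. This proves (6.1).

Now relabel representatives of the $g$ classes independently. By (6.1), they are disjoint with probability at most $(1+o(1))e^{-k^2g(g-1)/4}$. The ratio of the two laws is this probability times $R_k^g/R_{gk}$. By (2.3), $R_k^g/R_{gk}\sim e^{k^2g(g-1)/4}$. ∎

**Lemma 6.2.** *For $2\le d\le n^{1/100}$, we have $\mathbb E_{\rho_d}\varphi(G_d)\le n^{2d^2}$.*

*Proof.* Two factorizations of one graph determine a permutation $\sigma_v\in S_d$ at each vertex $v$, taking the first colour of an edge to its second colour. Let $k_{ab}=|\{v:\sigma_v(a)=b\}|$. The edges coloured $(a,b)$ form a perfect matching of this set. There are at most $2(k_{ab}/e)^{k_{ab}/2}$ choices for it.

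The number of sequences $(\sigma_v)$ with given $(k_{ab})$ is a coefficient of $\operatorname{per}(y)^n$. Take $y_{ab}=\sqrt{k_{ab}/n}$. By (F), this coefficient is at most $(d!/d^{d/2})^n\prod(n/k_{ab})^{k_{ab}/2}$. Hence
$$\sum_GF(G)^2\le(2n+2)^{d^2}(d!/d^{d/2})^n(n/e)^{nd/2}.$$
We also have $N_d\le2(nd/e)^{nd/2}/d!^n$ and $R_d\ge(n/e)^{nd/2}e^{-d^2}$. By (2.3), the expectation is $(1+o(1))N_d\sum_G F(G)^2/R_d^2$, and the claim follows. ∎

## 7. Counting the 1-factorizations

### 7.1 The lower bound

Put $\varepsilon_d=\mathbb E_{U_d}(1-\varphi)^+$.

**Lemma 7.1.** *For every $\eta>0$ there are arbitrarily large constants $Q$ such that, for large $n$, we have $\varepsilon_d\le\eta$ whenever $Q\le d\le m-Q$.*

*Proof.* We have $\varphi(G)=P_d^{-1}\sum_{M\subseteq G}\varphi(G-M)$. By (2.1),
$$\varepsilon_d\le\tau_d+\mathbb E_{U_{d-1}}\big[w(\bar H)(1-\varphi(H))^+\big]\le\varepsilon_{d-1}+\tau_d+\tau_{n-d}.\tag{7.1}$$
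The $\gamma_d$ are summable. So by Theorem 5.3(a), it suffices to make $\varepsilon_Q$ small for a large constant $Q$.

Fix a large $a$. By (E), there is a constant $A$ with $U_a(\varphi<1/A)\le1/a$ for large $n$. Put $\psi=\min(A,1/\varphi)$ on $a$-regular graphs. For $d$-regular $G$ with $d\ge a$, define
$$\chi(G)=\Pi_d^{-1}\sum_{\text{factorizations of }G}\psi(G_a).$$
In degree $a$ we have $\chi=\min(1,A\varphi)$. In higher degrees, $\chi$ obeys the same recursion as $\varphi$. So for $Q=ga$ with $g$ constant, the argument for (7.1) gives $\mathbb E_{U_Q}(1-\chi)^+\le Ca^{-\delta/5}+o(1)$.

By symmetry of the colours, $\psi(G_a)$ in this definition may be replaced by its average $\bar\psi$ over the $g$ groups of $a$ colours. Also $\mathbb E_{\rho_a}\psi\le1+o(1)$. Lemma 6.1 and Cauchy–Schwarz give
$$\mathbb E_{U_Q}(\chi-\varphi)^+\le(1+o(1))\,\mathbb E_{\rho_Q}(\bar\psi-1)^+\le A/\sqrt g+o(1).$$
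Take first $a$ and then $g$ large. ∎

By (2.1), with $d=n/2$,
$$F_n/\Pi_m=\mathbb E_{U_d}[\varphi(G)\varphi(\bar G)]\ge1-\varepsilon_d-\varepsilon_{m-d}=1-o(1).\tag{7.2}$$

### 7.2 The colour classes of a random 1-factorization

**Lemma 7.2.** *For $d\ge D$, we have $\mu(\|X(G_d)\|>d^{3/4})\le n^{-20}$. If also $d\le n^{1-\delta}$, then $\mathbb E_\mu\Psi(G_d)\le\log^3n$, and the codegrees of $G_d$ are at most $d^{1-\delta}\log n$ except with probability $n^{-20}$.*

*Proof.* By symmetry, for the two probability bounds we may fix the factorization and choose $d$ colours at random. At the cost of a factor $n$, we may instead choose each colour independently, with indicator $\xi_a$ of mean $p$.

Then $X=\sum(\xi_a-p)M_a$. The matrix Bernstein inequality [Tro] bounds the probability that $\|X\|>d^{3/4}$ by $2ne^{-c\sqrt d}$.

Each potential common neighbour of two vertices requires a pair of colours, and each colour is in at most two of these pairs. So codegree at least $3h$ requires $h$ disjoint chosen pairs. This has probability at most $(enp^2/h)^h$, which gives the codegree bound.

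It remains to count cycles. Let $\Delta_a$ be the expected relative entropy of $M_a$, given $M_1,\dots,M_{a-1}$, with respect to a uniform perfect matching of $\bar G_{a-1}$. By the chain rule, (3.3) and (7.2),
$$\sum_a\Delta_a=\mathbb E_\mu\sum_a\log\operatorname{pm}(\bar G_{a-1})-\log F_n\le Cn\log^2n .$$
So $\Delta_a\le C\log^2n$ for some $\ell_0\le a\le n/10$.

Fix a word of $\ell\le\ell_0$ colours. Let $Z\le n$ count the rooted, directed $\ell$-cycles that spell it. By symmetry, we may assume that its largest colour is $a$, occurring $i$ times.

Given the earlier matchings, there are at most $n^i$ candidate cycles, since each of the $i$ segments between edges of colour $a$ is determined by its first vertex. Each edge of $M_a$ lies in at most $2\ell$ counted cycles. So $Z\ge Ch$ forces $h$ cycles with disjoint sets of edges of colour $a$.

If $M_a$ were uniform, Lemma 2.2 would give $\Pr(Z\ge Ch)\le2^{ih}/h!$, and hence $\mathbb Ee^{cZ}\le C$. The entropy inequality now gives $\mathbb E_\mu Z\le C(1+\Delta_a)\le C\log^2n$. Sum over the $d^\ell$ words. ∎

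### 7.3 The upper bound

Let $H_d$ be the union of the last $d$ colour classes, and put
$$S=\log^+\varphi(G_D)+\log^+\varphi(H_D)+\sum_{D<d\le m}\big(\log^+w(G_d)+\log^+w(H_d)\big).$$
By (3.3), always $S\le Cn\log^2n$. Let $K_0=D^3$, and let $K_0\le K\le Cn\log^2n$. We derive two estimates on the event $S\le K$.

*The large degrees.* Let $D\le d\le m-D$. Apply Lemma 2.1 to $G$ and to $\bar G$. With (2.1) and (7.2), this gives
$$\mu(G_d=G,\ S\le K)\le e^{2K}\Pi_d\Pi_{m-d}/F_n\le2e^{2K}/N_d .$$
When $d\le n^{1-\delta}$, Lemma 7.2 shows that this measure is admissible after discarding mass $2n^{-20}$. So Theorem 5.3(b) applies to it. The degrees above $m-D$ contribute at most $n^{-1/2}$ in total, by (2.3). Hence
$$\mathbb E_\mu\Big[\sum_{d>b}\log^+w(G_d);\ S\le K\Big]\le CKb^{-\delta/5}\qquad(D\le b\le n).\tag{7.3}$$

*The first few colours.* Let $Q=gk\le n^{1/100}$. Let $\mathcal B$ be an isomorphism-invariant set of sequences of $k$ matchings, and put $\beta=\rho_k(\mathcal B)$. We claim that, for every $\theta>0$,
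$$\mu\big((M_1,\dots,M_k)\in\mathcal B,\ S\le K\big)\le\theta+4e^K\Pr\big(\operatorname{Bin}(g,\beta)\ge\theta g\big).\tag{7.4}$$

To see this, enlarge $\{S\le K\}$ to the event $\mathcal F$ that
$$\log^+\varphi(H_D)+\sum_{D<d\le m-Q}\log^+w(H_d)\le K .$$
By Lemma 2.1, any first $Q$ matchings have at most $e^K\Pi_{m-Q}$ completions in $\mathcal F$. By (2.1), (2.3) and (7.2), their law on $\mathcal F$ is therefore at most $2e^K\rho_Q$.

The event $\mathcal F$ is invariant under permutations of the first $Q$ colours. So the left side of (7.4) is at most the expectation, on $\mathcal F$, of the fraction of the $g$ groups that lie in $\mathcal B$. Lemma 6.1 now gives (7.4).

**Lemma 7.3.** *Under $\mu$, we have $S\le K_0$ whp.*

*Proof.* Consider the event $K/2<S\le K$. On it, either the sum over $d$ in $S$ exceeds $K/4$, or one of the first two terms exceeds $K/8$.

By (7.3) and its counterpart for $H_d$, the first possibility has probability $O(D^{-\delta/5})$.

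For the second, apply (7.4) with $k=D$, $g=\lceil\log^2n\rceil$, $\theta=20/g$ and $\mathcal B=\{\varphi(G_D)>e^{K/8}\}$. Lemma 6.2 gives $\beta\le e^{-K/10}$. So the probability is at most $20/g+4e^Kg^{20}e^{-2K}=O(\log^{-2}n)$. The same holds for $H_D$.

Sum over the $O(\log n)$ values $K=2^iK_0$. ∎

**Proof of Theorem 1.3(a).** It suffices to take $k=\lfloor n^{1/200}\rfloor$. Apply (7.4) with $K=K_0$, $g=k$ and $\theta=\beta+\eta$, for a fixed $\eta>0$. Since $K_0=o(k)$, Hoeffding's inequality and Lemma 7.3 give $\mu(\mathcal B)\le\rho_k(\mathcal B)+\eta+o(1)$, uniformly in $\mathcal B$. Both distributions are invariant under relabelling, so invariant sets determine their distance. ∎

Keep this value of $k$. Since $K_0k^{-\delta/5}=o(1)$, Lemma 7.3 and (7.3) give
$$\sum_{d>k}\log^+w(G_d)=o(1)\quad\text{whp under }\mu.\tag{7.5}$$
Lemma 7.1 and (2.3) give $\mathbb E_{U_k}|\varphi-1|=o(1)$. So $\varphi(G_k)=1+o(1)$ whp under $\rho_k$, and hence also under $\mu$.

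Thus all but $o(F_n)$ factorizations satisfy $\varphi(G_k)\prod_{d>k}w(G_d)\le1+o(1)$. Lemma 2.1 and (7.2) yield
$$F_n\sim\Pi_m.\tag{7.6}$$

### 7.4 Evaluating the product

Put $a=n/2$, $b=m-a$, $x=a/m$ and $y=b/m$. By (2.1),
$$\Pi_m=N_a^{-1}\prod_{d>a}P_d\prod_{d>b}P_d,$$
which involves only dense graphs. Summing the exponents in (3.2) gives
$$\prod_{d>a}P_d\sim((n-1)!!)^b\Big(\frac{m!}{a!\,m^b}\Big)^{n/2}\exp\Big(-\frac n4\log x-\frac b4+\frac{1-1/x}{24}-\frac y3\Big).$$
The other product is obtained by exchanging $(a,x)$ with $(b,y)$. Use (B) for $N_a$, together with
$$\Big(\tbinom ma x^ay^b\Big)^{-n/2}\sim(2\pi mxy)^{n/4}\exp\Big(\frac{1/(xy)-1}{24}\Big).$$
All dependence on $x$ and $y$ cancels, leaving
$$\Pi_m\sim2^{-1/2}((n-1)!!)^m(m!/m^m)^{n/2}(2\pi m)^{n/4}e^{-m/4-13/24}.$$
Finally, substitute
$$(n-1)!!=\sqrt2\,(n/e)^{n/2}e^{-1/(12n)+O(n^{-3})},\qquad m!=\sqrt{2\pi m}\,(m/e)^me^{1/(12m)+O(n^{-3})}.$$
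With (7.6), this proves Theorem 1.1. ∎

## 8. Applications

### 8.1 Random regular graphs

**Proof of Theorem 1.3(b).** Under $\mu$, the density of $G_d$ with respect to $U_d$ is $\varphi(G)\varphi(\bar G)\Pi_m/F_n$. By Lemma 7.1 and (7.6), it is at least $1-o(1)$ whp under $U_d$. A probability density with this property tends to 1 in $L^1$. ∎

**Corollary 8.1.** *Let $n$ be even and $d_1\le d_2$, with $d_1\to\infty$ and $n-d_2\to\infty$. Uniform $d_1$-regular and $d_2$-regular graphs can be coupled so that the first is whp a subgraph of the second.*

*Proof.* Couple them optimally to $G_{d_1}\subseteq G_{d_2}$. ∎

This proves the monotonicity conjecture of [GIM] (Gao, Isaev and McKay, 2022) in the stated range, including $d_2=d_1+1$ at every density in that range. Earlier cases are in [Gao, HLMP].

### 8.2 Sampling

Let $m_i(G)$ count the matchings with $i$ edges, and put $\omega(G)=m_{n/2-1}(G)/\operatorname{pm}(G)$. A polynomial bound on this ratio is the analogue of $P$-stability for perfect matchings.

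**Lemma 8.2.** *There is a constant $A$ such that, whp under $\mu$, every $d$ satisfies $\prod_{j\le d}w(G_j)\le n^{10}$ and $\omega(G_d)\le n^{A-2}$.*

*Proof.* Let $k=\lfloor n^{1/200}\rfloor$. For $d\le k$, Theorem 1.3(a) lets us work under $\rho_k$. For any $f\ge0$ and $a<d\le k$, Lemma 2.1 and (2.3) give
$$\mathbb E_{\rho_k}\Big[f(G_d);\ \varphi(G_a)\prod_{a<j<d}w(G_j)\le x\Big]\le2x\,\mathbb E_{U_d}[wf].\tag{8.1}$$

Choose $Q$ as in Lemma 7.1. Then $\varphi(G_Q)\le2$ except with probability $2\eta+o(1)$. By (D), $\mathbb E_{U_d}[w\log^+w]=O(d^{-3/2})$. Apply (8.1) with $a=Q$, $x=2e$ and $f=\log^+w$, stopping when the sum $\sum_{Q<j\le d}\log^+w(G_j)$ first exceeds 1. Markov's inequality shows that this sum stays at most 1, except with probability $O(\eta+Q^{-1/2})+o(1)$.

For $3\le d\le Q$, Markov's inequality and (E) give $w(G_d)\le\log n$ whp. Also $w(G_1)=1$, and Lemma 6.2 gives $w(G_2)=\varphi(G_2)\le n^9$ whp. Since $\eta$ is arbitrary and $Q$ arbitrarily large, these bounds and (7.5) prove the first assertion.

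For $2\le d\le k$, (C) gives $\mathbb E_{U_d}m_{n/2-1}\le Cn^2P_d$. Applying (8.1) with $a=0$, $x=n^{10}$ and $f=\omega$ proves the second assertion for these degrees. The case $d=1$ is immediate.

For $d>k$, we may assume $\|X(G_d)\|\le d^{3/4}$ by Lemma 7.2. Extend a matching that misses only $u,v$ to an involution $M$ with $M(u)=v$. The walk $MG_d/d$ satisfies (5.1), so its closed walks of length $L$ from $v$ have weight $(1+o(1))/n$. As in Lemma 5.1, those that repeat a pair of $M$ before their last step have weight $O(1/(nd))$. Hence there is an augmenting path on $2L$ vertices, and $\omega(G_d)\le n^{2L}$. ∎

**Proof of Theorem 1.2.** We use the algorithms of [JS] (Jerrum and Sinclair, 1989). In any graph, they sample matchings with weights $z^{|M|}$ to distance $\epsilon$. They also estimate the sum of the weights within a factor $1\pm\epsilon$, with probability at least $1-\epsilon$. For $z\ge1$, both run in time polynomial in $n$, $z$ and $1/\epsilon$.

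Take $z=n^A$, and put $Z(G)=\sum_jm_{n/2-j}(G)z^{-j}$. Use Theorem 1.1 to compute a number $T$ within a factor 2 of $n^{11}F_n$. One round of the sampler is as follows.

1. Start from $G_m=K_n$.
2. For $d=m,\dots,1$, sample a weighted matching $M_d$ of $G_d$. Abandon the round if it is not perfect. Otherwise put $G_{d-1}=G_d-M_d$.
3. Accept with probability $\min(1,W/T)$, where $W=\prod_dZ(G_d)$.

With exact subroutines, a round returns each factorization with probability $\min(1/W,1/T)$.

The sequence $m_i(G)$ is log-concave [HL]. So $\omega(G)\le n^{A-2}$ implies $Z(G)\le\operatorname{pm}(G)/(1-n^{-2})$. By Lemma 8.2 and (7.6), all but $o(F_n)$ factorizations have $W\le T$. Each of these is returned with probability exactly $1/T$, and no factorization has larger probability.

An accepted output is therefore at distance $o(1)$ from uniform. Some round among the first $n^{12}$ accepts whp; return the first accepted output, or a fixed factorization if there is none. Taking $\epsilon=n^{-30}$ changes the resulting distribution by $o(1)$. ∎

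## 9. Summary

The last row of Table 1 now has an asymptotic formula and a polynomial-time sampler. Both come from one estimate, Theorem 5.3, which uses the switch chain to control perfect matchings under a distribution known only through rough bounds.

The sampler has error $o(1)$. We do not obtain an arbitrarily small prescribed error for a fixed $n$, and the exponent of the running time is very large. We also do not prove rapid mixing of a local chain on the 1-factorizations themselves. These questions, and coloured degree sequences that are irregular, are not settled here.
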